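\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bb}{\mathrm{B}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\step}[1]{\medskip\noindent{\sc #1}}

\begin{document}

\title[The Fisher--Langer law for planar composites]{The Fisher--Langer law for planar composites with Ising-correlated conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

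\begin{abstract}
We study the effective conductivity of a planar medium whose local conductivity is a function of the nearby spins of an Ising model close to its critical temperature. We prove that, at any finite contrast, the temperature derivative of the effective conductivity is asymptotically proportional to the specific heat, as in the law predicted by Fisher and Langer for magnetic conductors. Below the critical temperature the law holds, with the same amplitude, for the geometric mean of the conductivities of the two pure phases, while the logarithm of their ratio follows the spontaneous magnetization. Both amplitudes are analytic in the contrast. The proof decomposes the homogenized coefficient over scales by a flow equation. Planar duality and reflection positivity then remove the long-range spin contributions, which by power counting would dominate the energy.
\end{abstract}
\maketitle
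\tableofcontents

\section{Introduction and main results}

\subsection{Conducting media with a critical microstructure}
Let $\sigma\in\{\pm1\}^{\Z^2}$ be a configuration of the nearest-neighbour Ising model at inverse temperature $\beta$ and zero field. Let the plane carry a scalar conductivity $a(\sigma,x)$, bounded above and below, whose value at $x$ is determined by the spins near $x$. For instance, tile $\R^2$ by the squares that have an edge $yz$ of $\Z^2$ as a diagonal, and set on each of them
\begin{equation}\label{example}
a=\exp\Big(\lambda\big(b_1\tfrac{\sigma_y+\sigma_z}{2}+b_2\,\sigma_y\sigma_z\big)\Big),\qquad \lambda,b_1,b_2\in\R.
\end{equation}
For $b_1=0$ this describes a magnet whose domain walls conduct differently from the bulk. For $b_1\neq0$ it describes a lattice gas or a binary mixture. The parameter $\lambda$ sets the contrast.

We write $\PP_\beta$ for the plus state, $\E=\E_\beta$ for its expectation, and $\square:=[-\frac12,\frac12]^2$. The medium is stationary and ergodic under integer shifts, so it homogenizes \cite{JKO}. When the rule defining $a$ has the symmetries of the lattice, the homogenized matrix is a scalar $\bar a^+(\beta)$, given for a unit vector $e$ by
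\begin{equation}\label{ahom}
\bar a^+e=\E\int_\square a(e+\nabla\chi),\qquad -\nabla\cdot a(e+\nabla\chi)=0,
\end{equation}
where $\nabla\chi$ is stationary, square integrable and of mean zero. The minus state, which is the law of $-\sigma$, gives in the same way $\bar a^-(\beta)$. The two values agree for $\beta\le\beta_c=\frac12\log(1+\sqrt2)$.

Our question is how $\bar a^\pm$ behave at $\beta_c$. The natural quantities to compare them with are the bond energy $u(\beta):=\E[\sigma_0\sigma_{e_1}]$ and the magnetization $m(\beta):=\E[\sigma_0]$. The specific heat is $2\beta^2u'(\beta)$. With $\xi:=|\beta-\beta_c|^{-1}$, the formulas of Onsager and Yang \cite{MW} give
\begin{equation}\label{onsager}
u'(\beta)\sim\tfrac4\pi\log\xi\quad\text{as }\beta\to\beta_c,\qquad m(\beta)\asymp\xi^{-\frac18}\quad\text{as }\beta\downarrow\beta_c .
\end{equation}

\subsection{The resistive anomaly}
Fisher and Langer \cite{FL} predicted in 1968 that the temperature derivative of the resistivity of a magnet diverges like the specific heat at the Curie point. Their argument is based on the scattering of electrons by spin fluctuations. It was extended to the ordered phase and to other transitions in \cite{RG,AHB}.

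The same singularity has been predicted for classical heterogeneous media. Stell and H{\o}ye \cite{SH} did so for the dielectric constant of a critical fluid. The work closest to ours is that of Papanikolaou, Fernandes, Fradkin, Phillips, Schmalian and Sknepnek \cite{PFF}. They argued that the singular part of the conductivity of an Ising-correlated medium combines the magnetization and the energy, and they supported this at small contrast by simulating a resistor network. Conductor--insulator networks with Ising correlations were simulated in \cite{BK}.

On the mathematical side, the dependence of the homogenized coefficient on a parameter of the law is understood for independent perturbations \cite{Mou,DG}. The quantitative theory for correlated fields \cite{AM,GNO} controls the homogenization error for a fixed law. To our knowledge, the singularity of an effective conductivity at a thermal critical point has not been identified rigorously before, even at small contrast.

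In this paper we identify it for planar Ising media at every finite contrast. For the example \eqref{example}, the results of Section \ref{sec:main} read as follows.

\begin{corollary}\label{cor}
Fix $b_1,b_2\in\R$. There are real-analytic functions $A(\lambda)=b_2\lambda+O(\lambda^2)$ and $M(\lambda)=b_1\lambda+O(\lambda^2)$ on $\R$ such that, for every $\lambda$, the medium \eqref{example} satisfies
\begin{align*}
\frac{\dd}{\dd\beta}\log\sqrt{\bar a^+\bar a^-}&=\Big(\frac4\pi A(\lambda)+o(1)\Big)\log\frac1{|\beta-\beta_c|}&&\text{as }\beta\to\beta_c,\\
\frac{\bar a^\pm(\beta)}{\bar a^\pm(\beta_c)}&=1\pm\big(M(\lambda)+o(1)\big)\,m(\beta)&&\text{as }\beta\downarrow\beta_c .
\end{align*}
In particular, $A$ has only isolated zeros if $b_2\ne0$, and so does $M$ if $b_1\neq0$.
\end{corollary}

The next two paragraphs are heuristic. They explain the difficulty and the appearance of the geometric mean.

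\subsubsection{Power counting}
The expectation of a local even function of the spins has the singularity $\xi^{-1}\log\xi$ of the energy. But \eqref{ahom} is not local. Its expansion in the contrast couples $n$ spins through dipolar kernels, which are scale invariant. Spin averages on scale $\xi$ have size $\xi^{-1/8}$, so this scale should contribute $\xi^{-n/8}$ at order $n$. Above the critical temperature the odd orders vanish, yet each of the orders $n=2,4,6$ would still dominate the energy. The Fisher--Langer law thus requires cancellations up to the eighth power of the natural fluctuation scale.

\subsubsection{Duality}
By the theorem of Keller and Dykhne \cite{Kel,Dyk}, the medium $a'(\sigma,x):=a_0^2/a(-\sigma,x)$ has effective conductivity $a_0^2/\bar a^-$ in the plus state. This equals $\bar a^+$ exactly when $a_0=\sqrt{\bar a^+\bar a^-}$. For this choice, $a$ and $a'$ also respond in the same way to a large-scale fluctuation of the magnetization, since inversion and spin flip each change its sign. The two media differ microscopically. We show that on scale $\ell$ they differ only by about $\ell^{-1}$, and this yields the required cancellations all at once.

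\subsection{Assumptions and formulation of the main results}\label{sec:main}
We work in the interval $I:=(\beta_c-\frac1{10},\beta_c+\frac1{10})$ and with the following media.

\begin{assumption}[Local and symmetric rule]\label{ass}
We have $a=e^b$, where $b(\sigma,x)$ is real, bounded and measurable. It depends only on the spins within a fixed distance $r_0$ of $x$, and $b(g\sigma,gx)=b(\sigma,x)$ for every isometry $g$ of $\Z^2$, every $\sigma$ and almost every $x$.
\end{assumption}

No smallness, monotonicity or symmetry under $\sigma\mapsto-\sigma$ is assumed. We set
\[
\alpha(\beta):=\sqrt{\bar a^+(\beta)\,\bar a^-(\beta)} .
\]
This is the effective conductivity itself when $\beta\le\beta_c$, and for all $\beta$ when $b$ is even in $\sigma$.

\begin{theorem}[Fisher--Langer law]\label{thm:FL}
Under Assumption \ref{ass}, the functions $\bar a^\pm$ are continuous on $I$ and continuously differentiable on $I\setminus\{\beta_c\}$. There is $A(b)\in\R$ such that the two-sided limit
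\[
\lim_{\beta\to\beta_c}\frac{(\log\alpha)'(\beta)}{u'(\beta)}=A(b)
\]
holds.
\end{theorem}

The second result describes the splitting of the two phases.

\begin{theorem}[Order parameter law]\label{thm:M}
Under Assumption \ref{ass}, there is $M(b)\in\R$ such that
\[
\lim_{\beta\downarrow\beta_c}\frac1{2m(\beta)}\log\frac{\bar a^+(\beta)}{\bar a^-(\beta)}=M(b).
\]
\end{theorem}

\begin{remark}
The geometric mean cannot be replaced by the arithmetic one. The two theorems give
\[
\tfrac12(\bar a^++\bar a^-)=\alpha(\beta_c)\big(1+(\tfrac12M^2+o(1))\,m^2\big),
\]
and $m^2\asymp(\beta-\beta_c)^{1/4}$ dominates the energy.
\end{remark}

The amplitude $A$ can vanish. If $b$ is odd in $\sigma$, then $\alpha\equiv1$ by duality. The next result shows that the amplitudes are nonzero at all but isolated contrasts as soon as they are nonzero to first order.

\begin{proposition}[Analyticity of the amplitudes]\label{prop:an}
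Under Assumption \ref{ass}, the maps $\lambda\mapsto A(\lambda b)$ and $\lambda\mapsto M(\lambda b)$ are real-analytic on $\R$. If $b_{\rm ev}$ and $b_{\rm odd}$ are the even and odd parts of $\sigma\mapsto\int_\square b(\sigma,\cdot)$, their derivatives at $\lambda=0$ are, respectively,
\[
\lim_{\beta\to\beta_c}\frac{\partial_\beta\E_\beta[b_{\rm ev}]}{u'(\beta)}
\qquad\text{and}\qquad
\lim_{\beta\downarrow\beta_c}\frac{\E_\beta[b_{\rm odd}]}{m(\beta)} .
\]
\end{proposition}

In the example \eqref{example} we have $\E[b_{\rm ev}]=b_2u$ and $\E[b_{\rm odd}]=b_1m$. Corollary \ref{cor} therefore follows from these three statements and \eqref{onsager}.

\subsection{Scope of the results}
Our theorems concern classical conduction in a continuum medium. They do not address the electronic scattering model of \cite{FL}, the case of infinite contrast, or dimension three. The proof uses planarity and the symmetries of the square lattice in an essential way.

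\section{Structure of the proof}

\subsection{Strategy of the proof}
An even observable of range $\ell$ responds to the temperature at most $\ell$ times as strongly as the energy does (Lemma \ref{lem:cov}). For a fixed observable, the ratio of the two responses converges (Lemma \ref{lem:ratio}). By dominated convergence, it then suffices to express $\alpha$ through a sum over scales of observables of range $\ell$ and size $\ell^{-1-\delta}$.

We obtain these observables by cutting off the dipolar interaction at scale $\ell$ and differentiating in $\ell$. We use the form of the cell problem due to Eyre and Milton \cite{EM}, which is a contraction at any finite contrast. The resulting flow is quadratic, like those of Polchinski \cite{Pol} and Duch \cite{Duch}. Decomposing a homogenization problem over scales by a semigroup is an idea we take from Gloria and Otto \cite{GO}.

We first prove that the flow decays at some small algebraic rate. The flow equation then becomes effectively linear with a decaying coefficient, and it improves any rate up to the one at which spatial averages of its increments fluctuate. That rate is $\ell^{-1/8}$ for a single medium. For the difference of the flows of $a$ and $a'$ it is $\ell^{-1}$, for two reasons. The trace of the increment is even in the spins, by duality. Its other components are antisymmetric under two perpendicular reflections, and reflection positivity forces such fields to have central limit scaling.

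We write $\|\cdot\|_p$ for the norm of $\LL^p(\PP_\beta)$ and $\bb_r(x)$ for Euclidean balls. Constants $c,C$ and those in $\lesssim$, $\asymp$ may depend on $r_0$, $\|b\|_\infty$, the parameter $\varrho$ below and the exponent $p$. They are uniform in $\beta\in I$. Radii of lattice boxes are rounded without comment. The facts that we quote about the Ising model are stated as (A1)--(A5) in Appendix \ref{app}.

\subsection{Local observables of the near-critical Ising model}
Let $\Lambda_R:=[-R,R]^2\cap\Z^2$ for $R\geq1$. A complex function $G(\sigma)$ is \emph{$R$-local} if it depends only on the spins in $\Lambda_R$. It is \emph{even} or \emph{odd} if $G(-\sigma)=\pm G(\sigma)$. Its translates are $G^x(\sigma):=G(\sigma_{x+\cdot})$.

\begin{lemma}[Covariances and response]\label{lem:cov}
Let $G$ be $R$-local. Then
\begin{equation}\label{cov}
|\Cov(G,G^x)|\lesssim\Big(1+\frac{|x|}R\Big)^{-2\gamma}\exp\Big(-\frac{c|x|}{R+\xi}\Big)\|G\|_2^2
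\end{equation}
with $\gamma=\frac18$, and with $\gamma=1$ if $G$ is even. Moreover, for $\beta\ne\beta_c$,
\begin{align}
|\partial_\beta\E_\beta G|&\lesssim\xi^2\,R\,\|G\|_2,\label{respgen}\\
|\partial_\beta\E_\beta G|&\lesssim(\log\xi)\,R\,\|G\|_2&&\text{if $G$ is even},\label{respeven}\\
|\E_\beta G|&\lesssim m(\beta)\,R^{\frac18}\|G\|_2&&\text{if $G$ is odd}.\label{respodd}
\end{align}
\end{lemma}

We call $G$ \emph{doubly antisymmetric} if it changes sign under the reflections in both coordinate axes, or under the reflections in both diagonals through the origin.

\begin{lemma}[Doubly antisymmetric observables]\label{lem:RP}
If $G$ is $R$-local and doubly antisymmetric, then for every finitely supported $h$,
\[
\Big\|\sum_{x\in\Z^2}h(x)G^x\Big\|_2\lesssim R\,\|h\|_{\ell^2}\|G\|_2 .
\]
\end{lemma}

High moments are needed only with a crude exponent. Let $d(\sigma,\tilde\sigma)$ be the number of sites at which two configurations differ.

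\begin{lemma}[Concentration]\label{lem:conc}
Let $0<\eta\le1$, and let $G$ be $R$-local with $|G(\sigma)-G(\tilde\sigma)|\le(R^{-2}d(\sigma,\tilde\sigma))^\eta$. Then $\|G-\E G\|_p\lesssim R^{-\eta/64}$ for every $p<\infty$.
\end{lemma}

\begin{lemma}[Ratio limits]\label{lem:ratio}
Let $G$ be local. If $G$ is even, then $\partial_\beta\E_\beta G/u'(\beta)$ has a finite limit as $\beta\to\beta_c$. If $G$ is odd, then $\E_\beta G/m(\beta)$ has a finite limit as $\beta\downarrow\beta_c$.
\end{lemma}

Let $\Pi_RG$ be the average of $G$ over the spins outside $\Lambda_R$ with respect to the uniform product measure. The operator $\Pi_R$ preserves parity and double antisymmetry. We call $G$ \emph{$\ell$-quasilocal} if
\[
\sup|G|\lesssim1\qquad\text{and}\qquad\sup|G-\Pi_RG|\lesssim e^{-cR/\ell}\quad\text{for all }R\ge1 .
\]

\subsection{Scale decomposition of the homogenized coefficient}
A complex field $\nu(\sigma,x)$ is \emph{admissible} if it has the locality and symmetry of Assumption \ref{ass} and $\|\nu\|_\infty\le\varrho$, for a fixed $\varrho\in[\frac12,1)$. Its \emph{dual} is
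\[
\nu'(\sigma,x):=-\nu(-\sigma,x).
\]
Objects built from $\nu'$ carry a prime.

For $\ell\ge1$, let $S_\ell$ be the Fourier multiplier on $\LL^2(\R^2;\mathbb C^2)$ with symbol
\[
\Big(2\frac{k\otimes k}{|k|^2}-\Id\Big)\big(1-e^{-\ell^2|k|^2}\big).
\]
It is a contraction. Its principal value kernel has mean zero on circles and is bounded by $C|x|^{-2}e^{-|x|/\ell}$. We define
\[
T_\ell:=\nu(1+S_\ell\nu)^{-1},\qquad D_\ell:=\sqrt2\,\ell\,(\operatorname{div},\operatorname{curl})\,e^{\ell^2\Delta/2}.
\]
Both $S_\ell$ and $T_\ell$ are symmetric for the bilinear pairing.

For an operator $X$ and a scalar function $\psi$, we write $X\psi$ for the matrix field with columns $X(\psi e_1)$ and $X(\psi e_2)$, and we set $\langle\varphi,X\psi\rangle:=\int\varphi\,X\psi$. For vectors or matrices, let $Y\diamond Z:=Y^\top\operatorname{diag}(1,-1)Z$. Since $2k\otimes k-|k|^2\Id=k\otimes k-k^\perp\otimes k^\perp$, we have
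\begin{equation}\label{dS}
\int Y^\top(\ell\partial_\ell S_\ell)Z=\int D_\ell Y\diamond D_\ell Z .
\end{equation}
The observables of our decomposition are the $2\times2$ matrices
\[
F_0:=\int_\square T_11,\qquad F_\ell:=-\int_\square(D_\ell T_\ell1)\diamond(D_\ell T_\ell1)\quad(\ell\ge1).
\]
They are integrated against $\dd\pi(\ell):=\delta_0+\mathbf 1_{\ell\ge1}\frac{\dd\ell}\ell$. In estimates, the index $\ell=0$ is read as scale $1$.

\begin{lemma}[Scale decomposition]\label{lem:det}
Let $\nu$ be admissible.
\begin{itemize}
\item[(i)] The operators $X=S_\ell$ and $X=(1+S_\ell\nu)^{-1}$ are uniformly bounded on $\LL^q$ for some $q>2$, and
\begin{equation}\label{CT}
\|\mathbf 1_{\bb_\ell(x)}X\mathbf 1_{\bb_\ell(y)}\|_{\LL^2\to\LL^2}\lesssim e^{-c|x-y|/\ell}.
\end{equation}
The matrix $F_\ell$ is well defined, $\ell$-quasilocal, and Lipschitz in $\nu$ for the supremum norms.
\item[(ii)] Let $g$ be a linear isometry of $\Z^2$ and let $J$ be the rotation by $\frac\pi2$. Then
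\begin{equation}\label{sym}
F_\ell(g\sigma)=gF_\ell(\sigma)g^\top,\qquad F'_\ell(\sigma)=-JF_\ell(-\sigma)J^{-1}.
\end{equation}
\item[(iii)] There is a scalar $\tau=\tau(\beta,\nu)$, holomorphic in $\nu$, such that $|\tau|\le\|\nu\|_\infty$ and
\begin{equation}\label{tau}
\tau\,\Id=\lim_{L\to\infty}\int_{[0,L]}\E F_\ell\,\dd\pi(\ell).
\end{equation}
If $\nu=\frac{a-a_0}{a+a_0}$ with $a$ bounded, $\operatorname{Re}a\ge c$ and $\operatorname{Re}a_0>0$, then $\tau=\frac{\bar a^+-a_0}{\bar a^++a_0}$.
\end{itemize}
\end{lemma}

\subsection{Decay along the flow}
On smooth fields, $T_\ell$ should be close to $\tau(1+\tau S_\ell)^{-1}$, its value for the constant medium $\nu\equiv\tau$. We therefore introduce
\[
Q_\ell:=1+\tau S_\ell,\qquad U_\ell:=Q_\ell T_\ell Q_\ell-\tau Q_\ell .
\]
Let $\mathcal B_\ell(x)$ be the set of functions supported in $\bb_\ell(x)$ with $|\varphi|\le1$ and $\ell|\nabla\varphi|\le1$. With $w(x):=(1+|x|)^{-5}$, we measure a random operator $X$ on scale $\ell$ by
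\[
N_{\ell,p}(X):=\sup_{x,y}\ \sup_{\varphi\in\mathcal B_\ell(x),\,\psi\in\mathcal B_\ell(y)}\frac{\|\langle\varphi,X\psi\rangle\|_p}{\ell^2\,w(\frac{x-y}\ell)} .
\]
Lemma \ref{lem:det} gives the deterministic bound
\begin{equation}\label{apriori}
N_{\ell,\infty}(U_\ell)\lesssim\|\nu\|_\infty .
\end{equation}

\begin{proposition}[An algebraic rate]\label{prop:alg}
There is $\kappa>0$ such that $N_{\ell,p}(U_\ell)\lesssim\ell^{-2\kappa}$ for all admissible $\nu$ and all $p<\infty$.
\end{proposition}

Both the proof of this rate and its improvement rest on the following representation.

\begin{lemma}[Integrated flow]\label{lem:flow}
Let $(X_\ell,G_\ell)=(U_\ell,F_\ell)$, or assume that $\tau'=\tau$ and let $(X_\ell,G_\ell)=(U_\ell-U'_\ell,F_\ell-F'_\ell)$. Set
\begin{equation}\label{eps1}
\varepsilon_\ell:=\|\nu\|_\infty N_{\ell,2}(X_\ell).
\end{equation}
Then $\|G_\ell\|_2\lesssim\varepsilon_\ell$ for $\ell\ge1$. For $L\geq1$, $\varphi\in\mathcal B_L(x)$ and $\psi\in\mathcal B_L(y)$,
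\begin{equation}\label{rep}
\langle\varphi,X_L\psi\rangle=\sum_{n\in\Z^2}(\varphi\psi)(n)\bigg(\int_{[0,L]}(G^n_\ell-\E G_\ell)\,\dd\pi-\int_L^\infty\E G_\ell\,\dd\pi\bigg)+\mathcal R,
\end{equation}
where
\[
\|\mathcal R\|_2\lesssim L\,w(\tfrac{x-y}L)\Big(1+\int_1^L\varepsilon_\ell\,\dd\ell\Big).
\]
Once Proposition \ref{prop:alg} is known, the same statements hold with
\begin{equation}\label{eps2}
\varepsilon_\ell:=\ell^{-\kappa}N_{\ell,2}(X_\ell)+\ell^{-3}.
\end{equation}
\end{lemma}

We can now state the central estimates. Item (iii) is the cancellation described in the introduction.

\begin{proposition}[Decay of the increments]\label{prop:sharp}
There is $\delta>0$ such that, for all admissible $\nu$:
\begin{itemize}
\item[(i)] $\|F_\ell\|_2\lesssim\ell^{-\frac18-\delta}$;
\item[(ii)] $\|F_\ell\|_2\lesssim\xi^C\ell^{-1-\delta}$ if $\beta\ne\beta_c$;
\item[(iii)] $\|F_\ell-F'_\ell\|_2\lesssim\ell^{-1-\delta}$ at every $\beta\in I$ for which $\tau'=\tau$.
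\end{itemize}
\end{proposition}

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:FL}: Fisher--Langer law}\label{sec:FL}
There are four steps. We represent $\bar a^\pm$ through the $F_\ell$, extend the response bounds to quasilocal observables, differentiate, and pass to the limit.

With Proposition \ref{prop:an} in mind, we allow complex $b$ with $|\operatorname{Im}b|\le\frac\pi8$. The Lax--Milgram lemma solves \eqref{ahom} and gives $\bar a^+=\E\int_\square a|e+\nabla\chi|^2$. Hence $\bar a^\pm$ and $\alpha$ lie in
\[
\mathcal K:=\{C^{-1}\le|z|\le C,\ |\arg z|\le\tfrac\pi8\},
\]
where we use principal branches.

\step{Step 1. Representation.}
For $a_0\in\mathcal K$, the field $\nu:=\frac{a-a_0}{a+a_0}$ is admissible, with $\varrho$ depending only on $\|b\|_\infty$. Set
\[
\tau^\pm(\beta,a_0):=\tanh\frac{\log\bar a^\pm(\beta)-\log a_0}2,\qquad H^\pm_\ell[a_0](\sigma):=\tfrac12\tr\big(F_\ell(\sigma)\pm F_\ell(-\sigma)\big).
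\]
We apply Lemma \ref{lem:det}(iii) to $a(\sigma,\cdot)$ and to $a(-\sigma,\cdot)$ and obtain
\begin{equation}\label{sumdiff}
\tau^+\pm\tau^-=\int\E_\beta H^\pm_\ell[a_0]\,\dd\pi(\ell).
\end{equation}
The function $H_\ell^+$ is even, $H^-_\ell$ is odd, and neither depends on $\beta$ when $a_0$ is fixed. By \eqref{sym},
\[
\tau=\tau^+,\qquad\tau'=-\tau^-,\qquad H^+_\ell=\tfrac12\tr(F_\ell-F'_\ell).
\]
For $a_0=\alpha(\beta)$ we have $\tau^+=-\tau^-$. Proposition \ref{prop:sharp}(iii) then gives, under $\PP_\beta$,
\begin{equation}\label{Hplus}
\|H^+_\ell[\alpha(\beta)]\|_2\lesssim\ell^{-1-\delta}.
\end{equation}

\step{Step 2. Quasilocal observables.}
Let $G$ be $\ell$-quasilocal and let $R\ge\ell$. We apply Lemma \ref{lem:cov} to each term of
\[
G=\Pi_RG+\sum_{j\ge0}(\Pi_{2^{j+1}R}-\Pi_{2^jR})G .
\]
Together with (A3), this shows that $\E_\beta G$ is $\mathrm C^1$ on $I\setminus\{\beta_c\}$, and that
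\begin{equation}\label{quasi}
\text{\eqref{respgen}--\eqref{respodd} hold with $\|G\|_2$ replaced by $\|G\|_2+e^{-cR/\ell}$.}
\end{equation}
Unless stated otherwise we take $R=C\ell\log(2\ell)$, so that $e^{-cR/\ell}\le\ell^{-3}$.

\step{Step 3. Differentiation.}
Fix $a_0$. By Proposition \ref{prop:sharp}(i), the integrals \eqref{sumdiff} converge uniformly in $\beta$. Their integrands are continuous in $\beta$ by (A1), (A3) and quasilocality. Hence $\bar a^\pm$ are continuous on $I$.

Proposition \ref{prop:sharp}(ii), applied to $\nu$ and $\nu'$, and \eqref{quasi} give $|\partial_\beta\E_\beta H^\pm_\ell|\lesssim\xi^C\ell^{-\delta/2}$. So \eqref{sumdiff} may be differentiated under the integral for $\beta\neq\beta_c$, and $\bar a^\pm$ are $\mathrm C^1$ there.

We differentiate at fixed $a_0$ and only afterwards set $a_0=\alpha(\beta)$. As $(\tau^+)^2=(\tau^-)^2$ for this value, we find
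\begin{equation}\label{derivative}
\big(1-(\tau^+)^2\big)\frac{(\log\alpha)'(\beta)}{u'(\beta)}=\int\frac{\partial_\beta\E_\beta H^+_\ell[a_0]}{u'(\beta)}\bigg|_{a_0=\alpha(\beta)}\dd\pi(\ell).
\end{equation}

\step{Step 4. Conclusion.}
By \eqref{Hplus}, \eqref{quasi} and \eqref{onsager}, the integrand in \eqref{derivative} is bounded by $C\ell^{-\delta/2}$, uniformly for $\beta$ near $\beta_c$. Also $\tau^+(\beta,\alpha(\beta))\to0$, by continuity. It remains to show that the integrand converges for each fixed $\ell$.

For $R\ge\ell$, the function $H^+_\ell[\alpha(\beta)]-\Pi_RH^+_\ell[\alpha(\beta_c)]$ is even and $\ell$-quasilocal. Its supremum is at most $C|\alpha(\beta)-\alpha(\beta_c)|+Ce^{-cR/\ell}$. By \eqref{quasi} with this $R$, its contribution to the integrand is at most $CRe^{-cR/\ell}+o(1)$ as $\beta\to\beta_c$. The contribution of the fixed local function $\Pi_RH^+_\ell[\alpha(\beta_c)]$ converges by Lemma \ref{lem:ratio}. Letting $R\to\infty$ proves the convergence of the integrand, and dominated convergence finishes the proof. \qed

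\subsection{Proof of Theorem \ref{thm:M}: Order parameter law}\label{sec:M}
We keep the setting of Section \ref{sec:FL}. For $a_0=\alpha(\beta)$, the identity \eqref{sumdiff} with the minus sign reads
\[
\frac2{m(\beta)}\tanh\Big(\frac14\log\frac{\bar a^+}{\bar a^-}\Big)=\int\frac{\E_\beta H^-_\ell[\alpha(\beta)]}{m(\beta)}\,\dd\pi(\ell).
\]
Proposition \ref{prop:sharp}(i), applied to $\nu$ and $\nu'$, gives $\|H^-_\ell\|_2\lesssim\ell^{-1/8-\delta}$. By \eqref{quasi}, the integrand is bounded by $C\ell^{-\delta/2}$. It converges for fixed $\ell$ by the argument of Step 4 above, now with \eqref{respodd} and the odd case of Lemma \ref{lem:ratio}. Since $\bar a^+/\bar a^-\to1$, the theorem follows. \qed

\subsection{Proof of Proposition \ref{prop:an}: Analyticity of the amplitudes}
Let $\lambda$ range over a bounded complex neighbourhood of a real interval, on which $|\operatorname{Im}\lambda|\,\|b\|_\infty\le\frac\pi8$. For each $\beta$, the coefficients $\bar a^\pm$ of $e^{\lambda b}$ are holomorphic in $\lambda$. For $\beta\ne\beta_c$ so is $(\log\alpha)'$, as a limit of uniformly bounded difference quotients.

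Sections \ref{sec:FL} and \ref{sec:M} show that the quotients in Theorems \ref{thm:FL} and \ref{thm:M} are bounded uniformly in $\lambda$ and in $\beta$ near $\beta_c$, and that they converge pointwise. By Vitali's theorem, the limits are holomorphic and the $\lambda$-derivatives converge. Finally, \eqref{ahom} gives
\[
\partial_\lambda\log\bar a^\pm|_{\lambda=0}=\E[b_{\rm ev}]\pm\E[b_{\rm odd}],
\]
which identifies the derivatives at zero. \qed

\subsection{Proof of Lemma \ref{lem:cov}: Covariances and response}
Let $\mathcal O_n$ be the $\sigma$-algebra of the spins with $|x|_\infty\ge n$. If $G$ is $r$-local and $r<n$, then $\E[G|\mathcal O_n]$ is a function of the spins on $\partial\Lambda_n$ with the same parity as $G$. We use the random-cluster measure $\mu$ and the coupling of (A5).

\step{Step 1. From $\LL^1$ to $\LL^\infty$.}
We claim that there is a constant $K$ such that, for $r$-local $G$ and $Kr\le c_0\xi$,
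\begin{equation}\label{harnack}
\|\E[G|\mathcal O_{Kr}]\|_\infty\lesssim\|G\|_1 .
\end{equation}
Let $\mathbb A$ consist of the edges of $\Lambda_{Kr}$ that lie neither in $\Lambda_r$ nor along $\partial\Lambda_{Kr}$. Let $\mathcal Z(s,t)$ be the Ising partition function of $\mathbb A$ with spins $s$ on $\partial\Lambda_r$ and $t$ on $\partial\Lambda_{Kr}$. Let $E_{\rm in}$ and $E_{\rm out}$ be the events that all edges of $\Lambda_r$, respectively of $\partial\Lambda_{Kr}$, are open, and put $\tilde\mu:=\mu(\,\cdot\,|E_{\rm in}\cap E_{\rm out})$. The random-cluster expansion gives
\[
\mathcal Z(s,t)\asymp\mathcal Z(+,+)\,\tilde\mu(\mathcal D_{s,t}),
\]
where $\mathcal D_{s,t}$ is the decreasing event that no open path in $\mathbb A$ joins boundary spins of opposite signs. Here we used that wiring the two boundaries together changes densities by a factor at most $2$.

Let $\mathcal D_s$ be the event that $\Lambda_{2r}\setminus\Lambda_r$ contains a dual circuit and that no open path of $\mathbb A$ within $\Lambda_{2r}$ joins opposite spins of $s$. Define $\mathcal D^t$ in the same way in $\Lambda_{Kr}\setminus\Lambda_{Kr/2}$. Then $\mathcal D_s\cap\mathcal D^t$ is the intersection of $\mathcal D_{s,t}$ with the two circuit events. The FKG inequality and (A5a) give $\tilde\mu(\mathcal D_{s,t})\asymp\tilde\mu(\mathcal D_s\cap\mathcal D^t)$. For $K$ large, (A5b) gives
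\[
\mu(\mathcal D_s\cap E_{\rm in}\cap\mathcal D^t\cap E_{\rm out})\asymp\mu(\mathcal D_s\cap E_{\rm in})\,\mu(\mathcal D^t\cap E_{\rm out}).
\]
So $\mathcal Z(s,t)$ is comparable to a function of $s$ times a function of $t$. The conditional laws of $\sigma|_{\Lambda_r}$ for different $t$ are therefore comparable with each other, and with their average. This proves \eqref{harnack}.

\step{Step 2. From $\LL^\infty$ to $\LL^1$.}
We claim that, for $r$-local $G$ with $|G|\le1$ and $16r\le n\le c_0\xi$,
\begin{equation}\label{mixing}
\|\E[G|\mathcal O_n]-\E G\|_1\lesssim(r/n)^\gamma .
\end{equation}
Suppose that $G$ is odd, and let $H$ be $\mathcal O_n$-measurable with $|H|\le1$. Flipping all clusters that meet $\Lambda_r$ shows that
\begin{equation}\label{onearm}
|\E[GH]|\le\mu(\Lambda_r\leftrightarrow\partial\Lambda_n)\lesssim(r/n)^{\frac18}.
\end{equation}
This gives \eqref{mixing} with $\gamma=\frac18$.

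It remains to treat even $G$ with $\gamma=1$. It suffices to prove $|\Cov(G,H)|\lesssim r/n$ for even functions $H$ of the spins on $\partial\Lambda_n$ with $|H|\le1$. As $G$ and $H$ are even, we may give the infinite cluster a uniform sign too. Given $\omega$, they are then uncorrelated unless two distinct clusters meet both $\Lambda_r$ and $\partial\Lambda_n$. By (A5c), this has probability $O(r/n)$.

We are left with the covariance of $\hat G:=\E[G|\omega]$ and $\hat H:=\E[H|\omega]$. These are functions of the partitions of $\Lambda_r$ and of $\partial\Lambda_n$ into clusters. Let $\hat G_k$ be the value of $\hat G$ when only the edges in $\Lambda_{2^kr}$ are kept. Let $\hat H_j$ be the value of $\hat H$ when only the edges outside $\Lambda_{2^{-j}n}$ are kept. Then:
\begin{itemize}
\item $\hat G-\hat G_k$ and $\hat G_{k+1}-\hat G_k$ vanish outside the event $\mathcal A(r,2^kr)$;
\item $\hat H-\hat H_j$ and $\hat H_{j+1}-\hat H_j$ vanish outside the event $\mathcal A(2^{-j}n,n)$.
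\end{itemize}
Put $g_k:=\hat G_k-\hat G_{k-1}$ and $h_j:=\hat H_j-\hat H_{j-1}$, with $\hat G_{-1}=\hat H_{-1}=0$. Let $N$ be the largest integer with $2^{N+2}r\le n$. We have
\[
\Cov(\hat G,\hat H)=\sum_{k+j\le N}\Cov(g_k,h_j)+\sum_{j\le N}\Cov(\hat G-\hat G_{N-j},h_j)+\Cov(\hat G,\hat H-\hat H_N).
\]
By (A5b) and (A5c), the terms of the first sum are at most $C2^{k+j-N}2^{-(1+c)(k+j)}$. Each of the remaining $N+2$ terms is at most $C2^{-(1+c)N}$, since the two arm events involved decouple by (A5b). The total is $O(2^{-N})=O(r/n)$.

\step{Step 3. Proof of \eqref{cov}.}
Let $n:=\min\{\frac14|x|_\infty,c_0\xi\}$. If $n<16K^2R$, then $|x|\lesssim R$ or $\xi\lesssim R$, and \eqref{cov} follows from the Cauchy--Schwarz inequality and \eqref{gap}.

Otherwise we condition successively on $\mathcal O_{KR}$, $\mathcal O_{n/K}$ and $\mathcal O_n$, using \eqref{harnack}, then \eqref{mixing}, then \eqref{harnack} again. This shows that $\tilde G:=\E[G|\mathcal O_n]-\E G$ satisfies
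\[
\|\tilde G\|_\infty\lesssim(R/n)^\gamma\|G\|_1.
\]
The Markov property gives $\Cov(G,G^x)=\Cov(\tilde G,\tilde G^x)$. By \eqref{gap}, this is at most $C(R/n)^{2\gamma}e^{-c|x|/\xi}\|G\|_1^2$ in modulus, which implies \eqref{cov}.

\step{Step 4. The response bounds.}
Let $\beta\ne\beta_c$. The form $(G,H)\mapsto\sum_x\Cov(G,H^x)$ is nonnegative. By (A3) and the Cauchy--Schwarz inequality for this form,
\[
|\partial_\beta\E_\beta G|^2\le\sum_x\Cov(G,G^x)\ \sum_x\Cov(\mathsf e,\mathsf e^x).
\]
By \eqref{cov}, the first sum is $O(\xi^2R^2\|G\|_2^2)$ in general and $O(R^2\log\xi\,\|G\|_2^2)$ for even $G$. The second sum is $O(\log\xi)$. This proves \eqref{respgen} and \eqref{respeven}.

The bound \eqref{respodd} is trivial if $\beta\le\beta_c$ or $16KR>c_0\xi$. In the remaining case, apply \eqref{onearm} to $\E[G|\mathcal O_{KR}]$ with $H=1$ and $n=c_0\xi$, and use \eqref{harnack} and \eqref{onsager}. \qed

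\subsection{Proof of Lemma \ref{lem:RP}: Doubly antisymmetric observables}
Let $(v_1,v_2)$ be $4R(e_1,e_2)$ or $4R(e_1+e_2,e_1-e_2)$, so that $v_1$ and $v_2$ are normal to the two mirrors.

Let $v\in\{v_1,v_2\}$. Suppose that a local function $Y$ depends only on the strip $\{|x\cdot v|\le\frac12|v|^2\}$ and changes sign under the reflection with normal $v$. For $j\ne0$, the bisector of $0$ and $jv$ is a line of sites, and the reflection in it sends $Y$ to $-Y^{jv}$. Reflection positivity (A2) gives
\[
\E[\bar Y\,Y^{jv}]\le0\qquad(j\neq0).
\]
On the other hand, $\frac1N\|\sum_{j=1}^NY^{jv}\|_2^2\ge0$. Letting $N\to\infty$, we obtain $\sum_{j\ne0}|\E[\bar YY^{jv}]|\le\|Y\|_2^2$, and therefore
\[
\Big\|\sum_jh(j)Y^{jv}\Big\|_2^2\le2\|h\|_{\ell^2}^2\|Y\|_2^2 .
\]

We apply this first with $v=v_1$ and $Y=\sum_jh_2(j)G^{jv_2}$, and then with $v=v_2$ and $Y=G$. For product weights $h(i,j)=h_1(i)h_2(j)$ we get
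\begin{equation}\label{product}
\Big\|\sum_{i,j}h(i,j)G^{iv_1+jv_2}\Big\|_2^2\le4\|h\|_{\ell^2}^2\|G\|_2^2 .
\end{equation}
Taking truncated plane waves shows that the Fej\'er means of the spectral measure of the field $(G^{iv_1+jv_2})_{i,j}$ are bounded by $4\|G\|_2^2$. This measure thus has a density with the same bound, and \eqref{product} holds for all $h$.

Finally, $\Z^2$ is the union of at most $32R^2$ cosets of $\Z v_1+\Z v_2$. We sum \eqref{product} over them with the triangle and Cauchy--Schwarz inequalities. \qed

\subsection{Proof of Lemma \ref{lem:conc}: Concentration}
We compare $\PP_\beta$ with a measure made of independent blocks.

\step{Step 1. Relaxation of the magnetization.}
Let $m_r$ be the mean of $\sigma_0$ in $\Lambda_r$ with plus boundary condition. We claim that
\begin{equation}\label{mr}
m_r-m\lesssim r^{-\frac1{16}}.
\end{equation}
By (A5b) and (A5c), $m_r\lesssim r^{-1/8}$ for $r\le c_0\xi$. Monotonicity in $r$ and $\beta$ gives \eqref{mr} if $\beta\le\beta_c$ or $r\le\xi^2$.

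Let now $\beta>\beta_c$ and $r>\xi^2$. Consider the event that $\Lambda_r$ contains an open circuit around $\Lambda_{r/2}$ that is connected to infinity. If it fails, some point $x$ lies on a dual path of diameter at least $c\max\{r,|x|\}$. By (A1) and duality, this has probability at most $Cr^Ce^{-cr/\xi}\lesssim r^{-1}$. Given the outermost such circuit, the origin is connected to it with probability at least $m_r$. Hence $m\ge m_r(1-C/r)$.

\step{Step 2. Coupling.}
Tile $\Z^2$ by squares of side $\sqrt R$. Let $\sigma^\pm$ be independent on different tiles, with the Ising law with $\pm$ boundary condition on each tile. By monotonicity, there is a coupling with $\sigma^-\le\sigma\le\sigma^+$. Write $\mathsf M(\sigma):=\sum_{\Lambda_R}\sigma_x$.

We apply \eqref{mr} to the sites at distance at least $R^{1/4}$ from the boundary of their tile. With the independence of the tiles, this gives
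\[
\|\mathsf M(\sigma^\pm)\mp m|\Lambda_R|\|_p\lesssim R^{2-\frac1{64}}.
\]
We claim that
\begin{equation}\label{hamming}
\|\mathsf M(\sigma^+)-\mathsf M(\sigma)\|_p\lesssim R^{2-\frac1{64}}.
\end{equation}
If $\beta\le\beta_c$ or $R\le\xi^4$, then $m\lesssim R^{-1/32}$, and \eqref{hamming} follows from $\sigma\ge\sigma^-$.

Otherwise, let $Y_i$ be the sum of $\sigma_x-m$ over the $i$-th column of $\Lambda_R$, and let $\mathcal F_i$ be generated by the spins with $x_1\le i$. For $p\geq2$, interpolating \eqref{gap} with $|Y_i|\lesssim R$ gives $\|\E[Y_i|\mathcal F_{i-n}]\|_p\lesssim Re^{-cn/(p\xi)}$. For each $n\ge0$, the variables $\E[Y_i|\mathcal F_{i-n}]-\E[Y_i|\mathcal F_{i-n-1}]$ are martingale differences in $i$. Burkholder's inequality and summation over $n$ give
\[
\|\mathsf M(\sigma)-m|\Lambda_R|\|_p\lesssim\xi R^{\frac32}\le R^{\frac74}.
\]
This proves \eqref{hamming}.

\step{Step 3. Conclusion.}
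We may assume that $G$ is real. Within $\Lambda_R$ we have $2d(\sigma,\sigma^+)=\mathsf M(\sigma^+)-\mathsf M(\sigma)$. Hence $\|G(\sigma)-G(\sigma^+)\|_p\lesssim R^{-\eta/64}$.

Let $g$ be a median of $G(\sigma^+)$. There are $O(R)$ tiles meeting $\Lambda_R$, each with $O(R)$ sites. By the bounded differences inequality, the distance of $\sigma^+$ to each of the sets $\{G\le g\}$ and $\{G\ge g\}$ is $O(R^{3/2})$ in $\LL^p$. Thus $\|G(\sigma^+)-g\|_p\lesssim R^{-\eta/2}$, and the lemma follows. \qed

\subsection{Proof of Lemma \ref{lem:ratio}: Ratio limits}

\step{Step 1. Even observables.}
Put $t:=\beta-\beta_c$, $s:=\sinh2\beta$ and $\theta:=(1-s)^2/s\asymp t^2$. The integrals in (A4) can be written as
\[
g_x=\frac1s\int_0^\infty e^{-\theta v}p_v(x)\,\dd v,\qquad p_v(x):=\int_{[-\pi,\pi]^2}\cos(k\cdot x)\,e^{-v(2-\cos k_1-\cos k_2)}\,\dd k .
\]
For fixed $x$ we have $p_v(x)=\frac{2\pi}v+O(v^{-2})$ as $v\to\infty$. So $sg_x+2\pi\log\theta$ has $\theta$-derivative $O(|\log\theta|)$. Consequently, on both sides of $t=0$, the function $g_x$ has the form
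\[
P_0(\log|t|)+tP_1(\log|t|)+\rho(t),\qquad|\rho|+|t\rho'|\lesssim|t|^{\frac32},
\]
with the same polynomials $P_0,P_1$. In fact $\rho$ and $t\rho'$ are bounded by $t^2$ times a power of $|\log|t||$. This property is stable under sums, products and multiplication by analytic functions. By (A4), $\E_\beta G$ has the displayed form.

The bound \eqref{respeven} forces $P_0$ to be constant and $P_1$ to have degree at most one. Hence $\partial_\beta\E_\beta G/\log|t|$ converges, and \eqref{onsager} gives the claim.

\step{Step 2. Odd observables.}
The argument constructs Kesten's incipient infinite cluster \cite{Kes} by a circuit coupling, as in \cite{GPS}. Let $G$ be $R$-local, let $\beta>\beta_c$, and put $\hat G:=\E[G|\omega]$. Since $\hat G=0$ unless $\Lambda_R\leftrightarrow\infty$,
\[
\frac{\E_\beta G}{m}=\frac{\mu^\infty(\hat G)}{\mu^\infty(0\leftrightarrow\infty)},\qquad\mu^\infty:=\mu(\,\cdot\,|\Lambda_R\leftrightarrow\infty).
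\]
By the FKG inequality, the denominator is at least the probability that all edges of $\Lambda_R$ are open. It is also the numerator for $G=\sigma_0$. So it suffices to show that $\mu^\infty(\hat G)$ converges.

Let $\mu^n$ be the wired measure in $\Lambda_n$ conditioned on $\Lambda_R\leftrightarrow\partial\Lambda_n$. Under $\mu^n$ we compute $\hat G$ by giving the boundary cluster the sign $+$. Sample $\mu^\infty$ outside $\Lambda_n$. Then reveal the edges of $\Lambda_n$ one at a time, with common uniform variables, for $\mu^\infty$, for $\mu^n$ and for the free measure in $\Lambda_n$. The conditioning events are increasing, so the free configuration stays below the other two.

Choose the edges so as to explore the dual cluster of the outer boundary in the free configuration. By (A5a) at $\beta_c$ and monotonicity in $\beta$, the exploration stops at an open circuit around $\Lambda_R$, except with probability $O((R/n)^c)$. This circuit is open in all three configurations. Inside it, both conditioned measures equal the wired measure conditioned on joining $\Lambda_R$ to the circuit, and $\hat G$ is the same function of the inside. Thus
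\[
|\mu^\infty(\hat G)-\mu^n(\hat G)|\lesssim(R/n)^c\sup|G|
\]
uniformly in $\beta>\beta_c$. As $\mu^n(\hat G)$ is continuous in $\beta$, the limit exists. \qed

\subsection{Proof of Lemma \ref{lem:det}: Scale decomposition}

\step{Step 1. Proof of (i).}
The symbol of $S_1$ is entire and bounded on $\{|\operatorname{Im}k|\le2\}$. By Cauchy's estimate and scaling, $e^{\zeta\cdot x}S_\ell e^{-\zeta\cdot x}$ has norm at most $1+C\ell|\zeta|$ for $\ell|\zeta|\le1$. For $\ell|\zeta|\le c$, the conjugated Neumann series of $(1+S_\ell\nu)^{-1}$ therefore converges geometrically. This gives \eqref{CT}, and allows the operators to act on bounded fields.

By Calder\'on--Zygmund theory, $S_\ell$ is uniformly bounded on $\LL^4$. Interpolation gives $q>2$ with $\|S_\ell\|_{\LL^q\to\LL^q}\le\varrho^{-1/2}$, so the Neumann series also converges on $\LL^q$. This is Meyers' argument.

For two fields $\nu$ and $\tilde\nu$ we have
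\begin{equation}\label{resolvent}
T_\ell-\tilde T_\ell=(1+\nu S_\ell)^{-1}(\nu-\tilde\nu)(1+S_\ell\tilde\nu)^{-1}.
\end{equation}
The kernel of $D_\ell$ is $\ell^{-2}$ times a fixed Schwartz function of $x/\ell$. The assertions on $F_\ell$ now follow from \eqref{CT} and \eqref{resolvent}.

\step{Step 2. Proof of (ii).}
The first identity holds because $S_\ell$ commutes with isometries, and $\operatorname{div}$ and $\operatorname{curl}$ do so up to a sign that cancels in $\diamond$.

For the second, $JS_\ell J^{-1}=-S_\ell$ gives $T'_\ell(\sigma)=-JT_\ell(-\sigma)J^{-1}$. This settles $F_0$. Since $\operatorname{div}J=-\operatorname{curl}$ and $\operatorname{curl}J=\operatorname{div}$, we have $D_\ell JY\diamond D_\ell JZ=-D_\ell Y\diamond D_\ell Z$. This settles $F_\ell$ for $\ell\ge1$.

\step{Step 3. Proof of (iii).}
Let $\mathcal H$ be the space of $\Z^2$-stationary vector fields with squared norm $\E\int_\square|\cdot|^2$. Translations act unitarily on $\mathcal H$, and $S_\ell$ acts as a contraction. The Neumann series shows that $T_\ell1$ is the same field whether it is computed pathwise or in $\mathcal H$.

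We have $\partial_\ell T_\ell=-T_\ell(\partial_\ell S_\ell)T_\ell$. With \eqref{dS} in $\mathcal H$, this gives
\[
\E\int_\square T_L1=\int_{[0,L]}\E F_\ell\,\dd\pi .
\]
By the spectral theorem and ergodicity, $S_\ell$ converges strongly to an operator $S_\infty$. It equals $0$ on constants, $+1$ on mean-zero gradients and $-1$ on mean-zero divergence-free fields. Hence \eqref{tau} holds with
\[
\tau e=\E\int_\square Y,\qquad\text{where}\quad Y=\nu X,\quad X+S_\infty Y=e .
\]
The limit is scalar by \eqref{sym}, and it is holomorphic in $\nu$.

By orthogonality, $\|X\|_{\mathcal H}^2=1+\|Y\|_{\mathcal H}^2-|\tau|^2\geq1$. Therefore
\[
|\tau|^2\le1-(1-\|\nu\|_\infty^2)\|X\|_{\mathcal H}^2\le\|\nu\|_\infty^2 .
\]
Finally, let $\nu=\frac{a-a_0}{a+a_0}$. The fields $X=(a+a_0)(e+\nabla\chi)$ and $Y=(a-a_0)(e+\nabla\chi)$ satisfy $Y=\nu X$ and $X+S_\infty Y=(\bar a^++a_0)e$. The mean of $Y$ is $(\bar a^+-a_0)e$, which identifies $\tau$. \qed

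\subsection{Proof of Lemma \ref{lem:flow}: Integrated flow}
We derive the flow equation, bound its right-hand side, and then freeze the slowly varying test functions.

\step{Step 1. The flow equation.}
Differentiating the definition of $U_\ell$ gives
\[
\partial_\ell U_\ell=-(Q_\ell T_\ell-\tau)(\partial_\ell S_\ell)(T_\ell Q_\ell-\tau).
\]
Put $V_\ell:=D_\ell(T_\ell Q_\ell-\tau)=D_\ell Q_\ell^{-1}U_\ell$. By \eqref{dS},
\[
\ell\partial_\ell\langle\varphi,X_\ell\psi\rangle=\int P_z(\varphi,\psi)\,\dd z .
\]
For $X_\ell=U_\ell$, the integrand is $P_z(\varphi,\psi):=-(V_\ell\varphi\diamond V_\ell\psi)(z)$. For $X_\ell=U_\ell-U_\ell'$, it is
\[
P_z(\varphi,\psi):=-\big((V_\ell-V'_\ell)\varphi\diamond V_\ell\psi+V'_\ell\varphi\diamond(V_\ell-V'_\ell)\psi\big)(z).
\]
In the second case $\tau'=\tau$ gives $V_\ell-V_\ell'=D_\ell Q_\ell^{-1}X_\ell$. So in both cases every product has one factor built from $D_\ell Q_\ell^{-1}X_\ell$ and one built from $V_\ell$ or $V_\ell'$.

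Both $S_\ell$ and $D_\ell$ annihilate constants. Hence $V_\ell1=D_\ell T_\ell1$, and
\begin{equation}\label{density}
\int_{n+\square}P_z(1,1)\,\dd z=G_\ell^n .
\end{equation}

\step{Step 2. Size of the right-hand side.}
For a bounded Lipschitz function $\psi$, set
\[
[\psi]_z:=\sum_{y\in\ell\Z^2}w(\tfrac{y-z}\ell)\sup_{\bb_\ell(y)}\big(|\psi|+\ell|\nabla\psi|\big).
\]
The kernel of $D_\ell Q_\ell^{-1}$ is $\ell^{-2}$ times a Schwartz function of $x/\ell$, uniformly for $|\tau|\le\varrho$. We decompose this kernel and $\psi$ by a partition of unity on scale $\ell$, and use $w*w\lesssim w$. For each of the operators $X$ under consideration, this gives
\begin{equation}\label{Vbound}
\|(D_\ell Q_\ell^{-1}X\psi)(z)\|_p\lesssim N_{\ell,p}(X)\,[\psi]_z,\qquad1\le p\le\infty .
\end{equation}
Combined with \eqref{apriori}, it yields
\begin{equation}\label{Pbound}
\|P_z(\varphi,\psi)\|_2\lesssim\varepsilon_\ell\,[\varphi]_z[\psi]_z
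\end{equation}
for the choice \eqref{eps1}.

Assume now Proposition \ref{prop:alg}. By \eqref{Vbound} and Markov's inequality with large $p$, we have $|V_\ell\psi(z)|+|V'_\ell\psi(z)|\le\ell^{-\kappa}[\psi]_z$ outside an event of probability $O(\ell^{-6})$, and likewise for $\varphi$. On that event we bound both factors by \eqref{apriori}. This proves \eqref{Pbound} for the choice \eqref{eps2}.

For either choice, \eqref{density} gives $\|G_\ell\|_2\lesssim\varepsilon_\ell$.

\step{Step 3. Freezing the test functions.}
Let $1\le\ell\le L$, $\varphi\in\mathcal B_L(x)$ and $z\in n+\square$. We claim that
\begin{equation}\label{freeze}
|\varphi(n)|+[\varphi]_z\lesssim w(\tfrac{z-x}L),\qquad[\varphi-\varphi(n)]_z\lesssim\tfrac\ell L\,w(\tfrac{z-x}L).
\end{equation}
For $|z-x|\le3L$, this follows from the Lipschitz bound on $\varphi$, because $w$ has a finite first moment. For $|z-x|>3L$, we have $\varphi(n)=0$ and
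\[
[\varphi]_z\lesssim(L/\ell)^2(|z-x|/\ell)^{-5}\lesssim(\ell/L)^3w(\tfrac{z-x}L).
\]

By bilinearity, \eqref{Pbound} and \eqref{freeze},
\[
\|P_z(\varphi,\psi)-(\varphi\psi)(n)P_z(1,1)\|_2\lesssim\varepsilon_\ell\,\tfrac\ell L\,w(\tfrac{z-x}L)\,w(\tfrac{z-y}L).
\]
Integrating in $z$ and using \eqref{density}, we obtain
\begin{equation}\label{frozen}
\Big\|\ell\partial_\ell\langle\varphi,X_\ell\psi\rangle-\sum_n(\varphi\psi)(n)G^n_\ell\Big\|_2\lesssim\varepsilon_\ell\,\ell L\,w(\tfrac{x-y}L).
\end{equation}

The initial value is treated in the same way. The kernel of $S_1$ has mean zero on circles, so $|S_1\varphi(z)|\lesssim L^{-1}w(\frac{z-x}L)$, and likewise for $\psi$. By \eqref{CT} and \eqref{freeze} with $\ell=1$, the field $T_1(Q_1\psi-\psi(n))$ has norm at most $CL^{-1}w(\frac{n-y}L)$ in $\LL^2(n+\square)$. Hence
\[
\langle\varphi,U_1\psi\rangle=\sum_n(\varphi\psi)(n)\,(F_0^n-\tau\Id)+O\big(L\,w(\tfrac{x-y}L)\big),
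\]
and the same holds for $U_1'$. We integrate \eqref{frozen} against $\frac{\dd\ell}\ell$ over $[1,L]$ and rewrite $\tau$ by \eqref{tau}. This gives \eqref{rep}. \qed

\subsection{Proof of Proposition \ref{prop:alg}: An algebraic rate}
The fluctuations of $U_\ell$ are controlled by concentration. Its mean is controlled by the flow at small contrast, and by analyticity in general. We use Lemma \ref{lem:flow} only with the choice \eqref{eps1}.

\step{Step 1. Fluctuations.}
Let $\Phi(\sigma)$ be an entry of $\ell^{-2}\langle\varphi,U_\ell\psi\rangle$, with $\varphi\in\mathcal B_\ell(x)$ and $\psi\in\mathcal B_\ell(y)$. The fields $\nu(\sigma,\cdot)$ and $\nu(\tilde\sigma,\cdot)$ differ on a set of measure $O(d(\sigma,\tilde\sigma))$. By \eqref{resolvent}, H\"older's inequality and the $\LL^q$ bounds,
\[
|\Phi(\sigma)-\Phi(\tilde\sigma)|\lesssim\big(\ell^{-2}d(\sigma,\tilde\sigma)\big)^{1-\frac2q}.
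\]
By \eqref{resolvent} and \eqref{CT}, averaging out the spins at distance more than $C\ell\log(2\ell)$ from $x$ changes $\Phi$ by $O(\ell^{-1})$. Lemma \ref{lem:conc} then gives $\|\Phi-\E\Phi\|_p\lesssim\ell^{-2\kappa_1}$ for some $\kappa_1\in(0,\frac12)$ independent of $p$. We also have $|\Phi|\lesssim e^{-c|x-y|/\ell}$. The geometric mean of the two bounds gives
\begin{equation}\label{fluct}
N_{\ell,p}(U_\ell-\E U_\ell)\lesssim\ell^{-\kappa_1}.
\end{equation}

The field $\E[T_\ell1]$ is $\Z^2$-periodic and bounded in $\LL^2(\square)$. Its Fourier series shows that $|D_\ell\E[T_\ell1]|\lesssim\ell^{-1}$. Together with \eqref{Vbound} and \eqref{fluct}, this gives $\|V_\ell1(z)\|_2\lesssim\ell^{-\kappa_1}$. In particular,
\begin{equation}\label{meanF}
|\E F_\ell|\lesssim\ell^{-\kappa_1}.
\end{equation}

\step{Step 2. The mean at small contrast.}
Let $n_\ell:=N_{\ell,2}(\E U_\ell)$. We take the expectation in \eqref{rep} and use \eqref{fluct} and \eqref{meanF}. This gives
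\[
n_L\le CL^{-\kappa_1}+\frac{C\|\nu\|_\infty}L\int_1^Ln_\ell\,\dd\ell .
\]
Multiply by $L^{\kappa_1}$ and take the supremum over a bounded range of $L$. If $\|\nu\|_\infty\le\delta_0$ for a small constant $\delta_0$, the last term can be absorbed. In that case $n_L\lesssim L^{-\kappa_1}$.

\step{Step 3. The mean at any contrast.}
As in \cite{GP}, we use holomorphic dependence on the contrast. The fields $z\nu$ with $|z|\le\varrho^{-1/2}$ are admissible with parameter $\sqrt\varrho$. For fixed test functions,
\[
z\mapsto\frac{\E\langle\varphi,U_\ell[z\nu]\psi\rangle}{\ell^2\,w(\frac{x-y}\ell)}
\]
is holomorphic on this disc, and bounded by \eqref{apriori}. By Step 2 it is $O(\ell^{-\kappa_1})$ for $|z|\le\delta_0$. Hadamard's three circles theorem bounds it at $z=1$ by $C\ell^{-\vartheta\kappa_1}$, where $\vartheta\in(0,1)$ depends only on $\delta_0$ and $\varrho$. With \eqref{fluct}, the proposition follows for $2\kappa=\vartheta\kappa_1$. \qed

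\subsection{Proof of Proposition \ref{prop:sharp}: Decay of the increments}
We use Lemma \ref{lem:flow} with the choice \eqref{eps2}. For (i) and (ii) we take $X_\ell=U_\ell$, and for (iii) we take $X_\ell=U_\ell-U_\ell'$. Set $\gamma=\frac18$ in case (i) and $\gamma=1$ in the other two cases. In case (ii), and only there, the constants may contain a fixed power of $\xi$.

\step{Step 1. Spatial averages of the increments.}
Let
\[
\Av_L(G):=\sup_h\Big\|L^{-2}\sum_nh(n)(G^n-\E G)\Big\|_2,
\]
where the supremum is over $|h|\le1$ supported in a ball of radius $L$. We claim that $G=\Pi_RG_\ell$ satisfies
\begin{equation}\label{av}
\Av_L(G)\lesssim(R/L)^\gamma\log(2L)\,\|G\|_2 .
\end{equation}
In cases (i) and (ii), this follows by summing \eqref{cov} over $|x|\le2L$. We use its algebraic factor in case (i) and its exponential factor in case (ii).

In case (iii), we split the matrix $G_\ell=F_\ell-F'_\ell$ according to \eqref{sym}:
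\begin{itemize}
\item its trace equals $\tr F_\ell(\sigma)+\tr F_\ell(-\sigma)$, and is even;
\item its off-diagonal entries change sign under both axis reflections;
\item the difference of its diagonal entries changes sign under both diagonal reflections.
\end{itemize}
We apply \eqref{cov} with $\gamma=1$ to the trace, and Lemma \ref{lem:RP} to the other three components. This proves \eqref{av}.

For $\ell\le L$ we choose $R=C\ell\log(2L)$. Quasilocality then gives
\begin{equation}\label{av2}
\Av_L(G_\ell)\lesssim\log^2(2L)\big((\ell/L)^\gamma\|G_\ell\|_2+L^{-2}\big).
\end{equation}

\step{Step 2. Iteration.}
We insert \eqref{av2} and $\|G_\ell\|_2\lesssim\varepsilon_\ell$ into \eqref{rep}. Since $\varphi\psi=0$ unless $|x-y|\le2L$, we obtain
\[
N_{L,2}(X_L)\lesssim L^{-\gamma}\log^2(2L)\Big(1+\int_1^L\ell^\gamma\varepsilon_\ell\,\frac{\dd\ell}\ell\Big)+\int_L^\infty\varepsilon_\ell\,\frac{\dd\ell}\ell .
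\]
Suppose that $N_{\ell,2}(X_\ell)\lesssim\ell^{-s}$ for some $s\ge0$. By \eqref{eps2}, the last display gives
\[
N_{L,2}(X_L)\lesssim L^{-\min\{\gamma,\,s+\kappa\}}\log^3(2L).
\]
The hypothesis holds for $s=0$ by \eqref{apriori}. After a number of steps depending only on $\kappa$, we reach $N_{\ell,2}(X_\ell)\lesssim\ell^{-\gamma+\kappa/2}$. Hence
\[
\|G_\ell\|_2\lesssim\varepsilon_\ell\lesssim\ell^{-\gamma-\kappa/2},
\]
which proves the three assertions with $\delta=\kappa/2$. \qed

\appendix
\section{Known results on the planar Ising model}\label{app}
We use the Markov property, the FKG and GHS inequalities, and the standard comparison and duality properties of the random-cluster model; see \cite{FV,Gri}. The more specific inputs are the following. They hold uniformly for $\beta\in I$.

\medskip\noindent{\bf (A1) Exact solution} \cite{MW}.
The asymptotics \eqref{onsager} hold. The Gibbs state is unique for $\beta\le\beta_c$, so $\PP_\beta\to\PP_{\beta_c}$ weakly as $\beta\to\beta_c$. For $\beta\ne\beta_c$, the covariance $\Cov(\sigma_0,\sigma_x)$ decays exponentially with rate at least $c/\xi$. For $\beta<\beta_c$, $\E[\sigma_0\sigma_x]\le e^{-c|x|/\xi}$.

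\medskip\noindent{\bf (A2) Reflection positivity and mass gap} \cite{FILS,FV}.
Let $\Theta$ be the reflection in a horizontal, vertical or diagonal line of sites. If $G$ depends only on the spins in one of the two closed half-planes, then $\E[\bar G\,(G\circ\Theta)]\ge0$.

If $G$ and $H$ depend on two half-planes separated by a horizontal or vertical strip of width $n$, then
\begin{equation}\label{gap}
|\Cov(G,H)|\le e^{-cn/\xi}\|G\|_2\|H\|_2 .
\end{equation}
We recall why. The unit shift is a self-adjoint contraction for the scalar product given by reflection positivity, and the corresponding norm is at most $\|\cdot\|_2$. By the FKG inequality, covariances of local functions are dominated by spin covariances. They therefore decay at rate at least $c/\xi$, by (A1). The spectral theorem then bounds the shift by $e^{-c/\xi}$ on the orthogonal complement of the constants.

\medskip\noindent{\bf (A3) Fluctuation formula.}
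Let $\mathsf e:=\sigma_0\sigma_{e_1}+\sigma_0\sigma_{e_2}$. For local $G$, the function $\E_\beta G$ is $\mathrm C^1$ on $I\setminus\{\beta_c\}$, and
\[
\partial_\beta\E_\beta G=\sum_x\Cov(G,\mathsf e^x).
\]
This is the limit of the same identity in boxes with plus boundary condition. By the FKG and GHS inequalities, the terms there are dominated by infinite-volume spin covariances, which are summable by \eqref{gap}.

\medskip\noindent{\bf (A4) Pfaffian formulas} \cite{MW,BTR}.
Correlations of the bond variables $\sigma_x\sigma_y$ are given by Pfaffians in the inverse of a periodic Kasteleyn operator, whose entries are Fourier integrals. Consequently, for each even local $G$ there is a polynomial, with coefficients analytic near $\beta_c$, that expresses $\E_\beta G$ for all $\beta\ne\beta_c$ in terms of finitely many of the integrals
\[
g_x(\beta):=\int_{[-\pi,\pi]^2}\frac{\cos(k\cdot x)\,\dd k}{\cosh^22\beta-\sinh2\beta\,(\cos k_1+\cos k_2)},\qquad x\in\Z^2 .
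\]

\medskip\noindent{\bf (A5) Near-critical random-cluster model.}
Let $\mu$ be the random-cluster measure on $\Z^2$ with cluster weight $2$ and edge parameter $1-e^{-2\beta}$. A sample of $\PP_\beta$ is obtained from $\omega\sim\mu$ by giving independent uniform signs to the finite clusters and the sign $+$ to the infinite one \cite{Gri}.

Let $\mathcal A(r,R)$ be the four-arm event that the annulus between $\partial\Lambda_r$ and $\partial\Lambda_R$ is crossed by two distinct clusters of the restriction of $\omega$ to it. We take $\mathcal A(r,r)$ to be the sure event. There is $c_0>0$ such that the following hold for $2\le2r\le R\le c_0\xi$.
\begin{itemize}
\item[(a)] Under any boundary condition, the annulus between $\partial\Lambda_r$ and $\partial\Lambda_{2r}$ contains a surrounding open circuit with probability at least $c$. The same holds for dual circuits.
\item[(b)] If $E$ depends on the edges in $\Lambda_r$ and $E'$ on the edges outside $\Lambda_R$, then
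\[
|\mu(E\cap E')-\mu(E)\mu(E')|\lesssim\tfrac rR\,\mu(E)\mu(E').
\]
\item[(c)] $\mu(\Lambda_r\leftrightarrow\partial\Lambda_R)\lesssim(r/R)^{1/8}$ and $\mu(\mathcal A(r,R))\lesssim(r/R)^{1+c}$.
\end{itemize}
These are results of Duminil-Copin and Manolescu \cite[Theorems 1.3, 1.4, 1.6 and Section 2]{DM}, specialized to the Ising case. There the correlation length is of order $\xi$, the critical one-arm probability is of order $R^{-1/8}$ \cite{DHN}, and the critical mixing rate is of order $R^{-1}$ \cite{HS}. Item (b) is then \cite[Theorem 1.6(ii), (iii), (v)]{DM}. The four-arm bound is \cite[Theorem 1.6(iv)]{DM}, combined with the stability and quasi-multiplicativity of arm events below the correlation length.

\end{document}
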